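# Categoricity in $L_{\kappa,\omega}$, for $\kappa$ measurable: transfer from limit cardinals, and upward

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa$ be measurable, let $T$ be a theory in $L_{\kappa,\omega}$, and let $\mu=\kappa+|T|$. We prove that if $T$ is categorical in one cardinal $\lambda\ge\mu^{+\omega}$, then it is categorical in every cardinal $\ge\min\{\lambda,\beth_{(2^\mu)^+}\}$. The cardinal $\lambda$ need not be a successor, and nothing is assumed about cardinal arithmetic.

## 0. Introduction

Our subject is the class of cardinals in which a theory $T\subseteq L_{\kappa,\omega}$ is categorical, for $\kappa$ measurable. We count the vocabulary in $|T|$, and put $\mu=\kappa+|T|$ and $h(\mu)=\beth_{(2^\mu)^+}$.

Kolman and Shelah [KS96] derived amalgamation below $\lambda$ from categoricity in $\lambda$. Shelah [Sh01] then proved that categoricity in a *successor* $\lambda$ implies categoricity throughout $[h(\mu),\lambda]$. He left open the case of limit $\lambda$, the transfer above $\lambda$, and amalgamation above $\lambda$. We settle all three for $\lambda\ge\mu^{+\omega}$.

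**Theorem 0.1.** *Let $\kappa$ be measurable. Suppose that either*

- *$\mathcal K$ is the class of models of a theory $T\subseteq L_{\kappa,\omega}$, ordered by elementarity for the fragment generated by $T$, and $\mu=\kappa+|T|$; or*
- *$\mathcal K$ is an abstract elementary class (AEC) with $LS(\mathcal K)<\kappa$, and $\mu=\kappa$.*

*If $\mathcal K$ is categorical in some $\lambda\ge\mu^{+\omega}$, then there is $\chi<h(\mu)$ such that $\mathcal K$ is categorical in every cardinal $\ge\min\{\lambda,\chi\}$. Moreover, $\mathcal K_{\ge\mu}$ has amalgamation.*

*In particular, categoricity in one cardinal $\ge h(\mu)$ implies categoricity in all of them.*

The closest earlier results are the following.

- For $\kappa$ strongly compact, Makkai and Shelah [MS90] transferred categoricity from a successor. Shelah and Vasey [SV24] removed the successor hypothesis.
- For $\kappa$ measurable, [SV24] obtains a transfer above $h(\aleph_{\kappa^+})$ assuming the weak GCH, that is, $2^\theta<2^{\theta^+}$ for all $\theta$. Replacing strong compactness by measurability without that assumption is left there to future work.
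- Vasey [Va19] transfers categoricity from any $\lambda\ge LS(\mathcal K)^{+\omega}$ in AECs with amalgamation and arbitrarily large models. This also assumes the weak GCH.
- A recent preprint of OpenAI [OA26a] proves eventual categoricity for all AECs in ZFC, with no numerical bound on the threshold. It therefore says nothing about a prescribed starting cardinal such as $\mu^{+\omega}$ or $h(\mu)$. Its companion [OA26b] shows that under CH the threshold $h(LS(\mathcal K))$ fails for general AECs.

Espíndola has announced eventual categoricity [Es19], and later the threshold $h(LS(\mathcal K))$ for all AECs [Es23]. The example of [OA26b] conflicts with the latter announcement. We use none of these four preprints.

Apart from the Kolman–Shelah theorem, measurability is used only to provide a functor giving proper extensions. Theorem 3.6 is the resulting ZFC statement about AECs with such a functor.

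Section 1 develops non-forking for finite tuples, Section 2 contains the constructions, and Section 3 proves the main theorems.

Several ideas are borrowed. Nice extensions come from [KS96]. The definition of non-forking and the proof of its local character come from [Sh01]. Giving up one cardinal to gain one dimension is the method of [Sh83] and [SV24], and building prime models in a successor cardinal follows [Sh09, Ch. III]. Lemma 2.12 adapts the Tarski–Vaught argument for stable systems [Sh90, Ch. XII]. Section 3 follows the Baldwin–Lachlan plan [BL71] of excluding Vaughtian pairs and then classifying by dimension, as does [OA26a].

The new step is Lemma 2.7. The functor gives a distinguished way to enlarge a system of models, and the lemma shows that any sufficiently long chain of enlargements agrees with it on a club. This replaces the weak diamond. It also lets uniqueness properties descend to smaller cardinals.

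## 1. Types and non-forking

**Context 1.1.** $\mathcal K=(K,\preceq)$ is an AEC and $\mu\ge LS(\mathcal K)$. Models of cardinality $<\mu$ are discarded. An *embedding* is a $\preceq$-embedding, and it is *over $M$* if it fixes $M$ pointwise. We use coherence and direct limits of directed systems without comment.

**Definition 1.2.** An *extension functor* is a functor $F$ from the category of models and embeddings to itself, together with natural embeddings $d_M:M\to F(M)$, such that:

(a) no $d_M$ is onto;

(b) if $M\preceq N$, then the images of $F(M)$ and $N$ in $F(N)$ intersect exactly in the image of $M$.

**Hypothesis 1.3.** Through Theorem 3.6 we assume:

(a) $\mathcal K$ has an extension functor $F$;

(b) $\mathcal K$ is categorical in $\lambda\ge\mu^{+\omega}$;

(c) $\mathcal K_{[\mu,\lambda)}$ has amalgamation.

*Small* means of cardinality $<\lambda$, and *large* means of cardinality $\ge\lambda$.

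Iterate $F$ along the ordinals, using $d$ at successor steps and direct limits at limit steps. Let $\mathrm{Op}$ be the $\lambda$-th iterate. By induction it is again an extension functor, and every $\mathrm{Op}(M)$ is large. From now on $d$ denotes its natural embedding. We regard $M$ as a submodel of $\mathrm{Op}(M)$, so $\mathrm{Op}(f)$ extends $f$. When $M\preceq N$, we regard $\mathrm{Op}(M)$ as a submodel of $\mathrm{Op}(N)$.

There are models in all cardinals $\ge\mu$, and none is maximal. Any two small models embed into the model of cardinality $\lambda$.

For $\mu<\theta\le\lambda$, call $N$ *$\theta$-saturated* if, whenever $M\preceq N$, $M\preceq M'$ and $\|M'\|<\theta$, the model $M'$ embeds into $N$ over $M$. *Saturated* means $\|N\|$-saturated. By back and forth, two saturated models of the same cardinality are isomorphic over any common submodel of smaller cardinality.

We quote four facts. Types are Galois types.

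**Fact 1.4.**

1. The model of cardinality $\lambda$ is saturated. Hence every large model is $\lambda$-saturated.
2. Over a small model $M$ there are at most $\|M\|$ types of finite tuples.
3. For $\mu<\theta\le\lambda$, a model is $\theta$-saturated iff it realizes all $1$-types over its submodels of cardinality $<\theta$.
4. Any AEC with Löwenheim–Skolem number $\le\mu$ whose models have cardinalities unbounded in $h(\mu)$ has arbitrarily large models.

Part (1) is in [Va17, §4], where amalgamation and absence of maximal models are assumed only below $\lambda$. For $L_{\kappa,\omega}$ it is already in [Sh01]. Part (2) is Morley's counting argument; see [Va17, §3]. Part (3) is [Sh09, II.1.14]. Part (4) combines the presentation theorem with the omitting types theorem; see [Sh09, Ch. I, §1] and [Sh90, Ch. VII, §5].

**Definition 1.5.** Let $b$ in $N$ and $b'$ in $N'$ be small tuples with the same index set. Write
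$$(b;N)\equiv(b';N')$$
if some small submodels of $N$ and $N'$, containing the respective tuples, have embeddings into a common model which identify $b$ with $b'$.

By amalgamation this is an equivalence relation. It is preserved by embeddings and by passing to subtuples. We omit the ambient models when they are clear. An embedding is treated as the tuple of its values, and a model as the tuple of its elements. Thus $\mathrm{tp}(b/M;N)$ is the class of $(M,b;N)$. We write $S(M)$ for the set of $1$-types over $M$, and $S^{<\omega}(M)$ for the set of types of finite tuples.

Amalgamating in cardinality $\|N\|$ gives the following principle.

> **(E)** If $(b;N)\equiv(b';N')$, $N$ is small, and $N'$ is $\|N\|^+$-saturated, then some embedding $N\to N'$ sends $b$ to $b'$.

There are two natural embeddings of $\mathrm{Op}(M)$ into $\mathrm{Op}^2(M)$, namely
$$u=d_{\mathrm{Op}(M)},\qquad v=\mathrm{Op}(d_M).$$
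They agree on $M$.

**Claim 1.6.** *If $x$ is a finite tuple and $y$ a small tuple in $\mathrm{Op}(M)$, then $(u(y),v(x))\equiv(v(y),u(x))$ in $\mathrm{Op}^2(M)$.*

*Proof.* Attach $\mathrm{Op}^n(M)$ to each linear order with $n$ points. To the insertion of a new point above exactly $k$ of them, attach the embedding $\mathrm{Op}^{n-k}(d_{\mathrm{Op}^k(M)})$. Two insertions commute, by naturality of $d$.

For a linear order $I$, take the direct limit $M_I$ over its finite subsets. We obtain embeddings $e_i:\mathrm{Op}(M)\to M_I$ for $i\in I$. If $i<j$, then $(e_i,e_j)=(gu,gv)$ for some embedding $g:\mathrm{Op}^2(M)\to M_I$.

Let $\nu=\mu+|y|$. Choose $I$ of cardinality $>\nu$ with a dense subset $I_0$ of cardinality $\le\nu$. Let $N\preceq M_I$ have cardinality $\nu$ and contain $e_k(y)$ for all $k\in I_0$. If $i<k<j$ and $k\in I_0$, then
$$(e_k(y),e_i(x))\equiv(v(y),u(x)),\qquad (e_k(y),e_j(x))\equiv(u(y),v(x)).$$
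If the claim failed, the tuples $e_i(x)$ would therefore have pairwise distinct types over $N$. This contradicts 1.4(2). $\square_{1.6}$

**Definition 1.7.** Let $M\preceq N$ be small. A type in $S^{<\omega}(N)$ *does not fork over $M$* if it is realized in $\mathrm{Op}(N)$ by a tuple from $\mathrm{Op}(M)$.

This notion is invariant under isomorphisms. It is preserved when $M$ is enlarged within $N$, and when the type is restricted to a submodel containing $M$.

**Claim 1.8.** *Let $M$ be small and $r\in S^{<\omega}(M)$.*

1. *For each small $M'\succeq M$, the type $r$ has exactly one extension $r^{M'}$ to $M'$ which does not fork over $M$. Consequently $(r^{M'})^{M''}=r^{M''}$ for small $M''\succeq M'$.*
2. *Suppose $M\preceq N$, $b\in N$ realizes $r$, and $M\preceq M'\preceq\mathrm{Op}(M)$ with $M'$ small. Then $b$ realizes $r^{M'}$ in $\mathrm{Op}(N)$.*
3. *If $r$ is a non-algebraic $1$-type, that is, one not realized in $M$, then $r^{M'}$ is non-algebraic.*
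4. *If $M$ is the union of a directed family of submodels $M_t$, then $r$ does not fork over some $M_t$. In particular, it does not fork over some submodel of cardinality $\mu$.*
5. *In (4), if $M_*\preceq M_t$ and $r\restriction M_t$ does not fork over $M_*$ for every $t$, then $r$ does not fork over $M_*$.*

*Proof.* (1), (2). Since $\mathrm{Op}(M)$ is large, some $x\in\mathrm{Op}(M)$ realizes $r$. The non-forking extensions of $r$ to $M'$ are exactly the types $\mathrm{tp}(x/M';\mathrm{Op}(M'))$ for such $x$.

There is an embedding $e:M'\to\mathrm{Op}(M)$ over $M$; fix any one. Fix also a realization $b\in N\succeq M$ of $r$. Shrinking $N$, we may assume it is small. Given $x$, use (E) to choose $g:N\to\mathrm{Op}(M)$ over $M$ with $g(b)=x$.

The map $\mathrm{Op}(e)$ is $ue$ on $M'$ and $v$ on $\mathrm{Op}(M)$. The map $\mathrm{Op}(g)$ is $ug$ on $N$ and $v$ on $\mathrm{Op}(M)$. With 1.6 this gives
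$$(M',x;\mathrm{Op}(M'))\equiv(ue,v(x))\equiv(ve,u(x))\equiv(e,b;\mathrm{Op}(N)).\tag{$*$}$$
The last term does not involve $x$, which proves uniqueness. Taking $e$ to be an inclusion proves (2).

(3) This follows from 1.2(b) for $\mathrm{Op}$.

(4) The model $\bigcup_t\mathrm{Op}(M_t)\preceq\mathrm{Op}(M)$ is large and extends $M$. So it realizes $r$, and the realization lies in some $\mathrm{Op}(M_t)$.

(5) Combine (4) and (1). $\square_{1.8}$

For $r,r'\in S^{<\omega}(M)$, choose a small $M'\succeq M$, a realization $b\in M'$ of $r$, and a realization $b'$ of $(r')^{M'}$. Put $r\otimes r'=\mathrm{tp}(bb'/M)$.

**Claim 1.9.** *This product is well defined, associative, and commutative up to interchanging the variables. For small $N\succeq M$ we have $(r\otimes r')^N=r^N\otimes(r')^N$.*

*Proof.* Fix $x,x'\in\mathrm{Op}(M)$ realizing $r,r'$. Embed $M'$ into $\mathrm{Op}(M)$ over $M$, sending $b$ to $x$. The first equivalence in $(*)$ shows that
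$$\mathrm{tp}(bb'/M)=\mathrm{tp}(u(x)v(x')/M).$$
So the product is well defined, and by 1.6 it is commutative.

For the last assertion we may assume $N\preceq\mathrm{Op}(M)$. Say $b'\in M''\succeq M'$, and work in $\mathrm{Op}(M'')$. Choose a small $N'\preceq\mathrm{Op}(M')$ containing $M'\cup N$. By 1.8(1),(2):

- $bb'$ realizes $(r\otimes r')^N$;
- $b$ realizes $r^N$;
- $b'$ realizes $(r')^{N'}$.

The last two statements say that $bb'$ realizes $r^N\otimes(r')^N$.

For associativity, take small $M=M_0\preceq M_1\preceq M_2\preceq M_3$ with $b_i\in M_i$ realizing $r_i^{M_{i-1}}$. Then $b_1b_2b_3$ realizes $(r_1\otimes r_2)\otimes r_3$. By the previous paragraph $b_2b_3$ realizes $(r_2\otimes r_3)^{M_1}$, so the triple also realizes $r_1\otimes(r_2\otimes r_3)$. $\square_{1.9}$

Fix $M_*\in K_\mu$, and let $M\succeq M_*$ be small. A finite tuple $(b_i)$ of elements is *free over $M$* if it realizes $\big(\bigotimes_i\mathrm{tp}(b_i/M_*)\big)^M$. The empty tuple is free. Claims 1.8 and 1.9 give the following.

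**Conclusion 1.10.** *For small base models extending $M_*$:*

1. *Free tuples with prescribed types over $M_*$ exist, and their type over the base is unique.*
2. *Freeness is preserved by permutations, by passing to subtuples, and by shrinking the base.*
3. *If $M\preceq N$, $b\in N$ is free over $M$, and $b'$ is free over $N$, then $bb'$ is free over $M$.*
4. *A tuple which is free over each member of a chain is free over its union.*
5. *If $b\in N$ is free over $M\preceq N$, then in $\mathrm{Op}(N)$ it is free over every small $M'$ with $M\preceq M'\preceq\mathrm{Op}(M)$.*
6. *The entries of a free tuple are distinct, provided their types over $M_*$ are non-algebraic.*

## 2. Constructions of rigid patterns

We build finite-dimensional systems of models whose parts fit together in only one way. Section 3 needs 2.4, 2.5, 2.10, 2.11 and 2.13.

**Data 2.1.** Fix $M_*\in K_\mu$ and non-algebraic types $p,q\in S(M_*)$, possibly equal. In this section all models extend $M_*$ and all embeddings are over $M_*$.

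**Definition 2.2.** Let $n\le\omega$. An *$n$-diagram* $\mathbf A$ consists of:

- a model $A_k$ for each finite $k\le n$;
- an embedding $A_\sigma:A_k\to A_l$ for each strictly increasing $\sigma:k\to l$, respecting identities and composition;
- if $n\ge1$, an element $a\in A_1$ realizing $q$.

The image of $A_0$ in $A_k$ is the *base* of $A_k$. The $k$ images of $a$ in $A_k$ are its *vertices*. A *morphism* of diagrams is a family of embeddings which commutes with the maps $A_\sigma$ and preserves $a$. We write $\mathbf A\preceq\mathbf B$ if the inclusions form a morphism. The truncations $\mathbf A\restriction k$ and the diagram $\mathrm{Op}(\mathbf A)$ are defined in the evident way.

A *pattern* is a diagram of small models in which the vertices of each $A_k$ are free over its base. It has *size* $\nu$ if every $A_k$ has cardinality $\nu$. It is *saturated* if every $A_k$ is saturated.

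An extension $\mathbf A\preceq\mathbf B$ of patterns is *nice* if there is a morphism $e:\mathbf B\to\mathrm{Op}(\mathbf A)$ over $\mathbf A$.

For finite sets of ordinals $t\subseteq s$, write $A_s=A_{|s|}$, and let $A_{ts}:A_t\to A_s$ be the map given by the position of $t$ in $s$. If $\mathbf A$ is an $\omega$-diagram and $\theta$ is a cardinal, $\mathbf A(\theta)$ denotes the direct limit of the $A_s$ over all finite $s\subseteq\theta$.

In the rest of this section $n$ is finite.

**Definition 2.3.** A *shape* is a pair $(V,Q)$, where $V$ is a finite subset of $\mathrm{Ord}\cup\{\infty\}$, and $Q$ is a non-empty family of subsets of $V\setminus\{\infty\}$ which is closed under subsets.

Let $\mathbf A$ be an $n$-pattern, and suppose all members of $Q$ have at most $n$ elements. A *placement* $f$ of $\mathbf A$ in $N$, of shape $(V,Q)$, consists of embeddings $f_s:A_s\to N$ for $s\in Q$ and elements $f(i)\in N$ for $i\in V$, such that:

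(a) $f_sA_{ts}=f_t$ whenever $t\subseteq s\in Q$;

(b) $f(i)=f_{\{i\}}(a)$ whenever $\{i\}\in Q$;

(c) $f(i)$ realizes $q$ if $i$ is an ordinal, and realizes $p$ if $i=\infty$;

(d) $(f(i))_{i\in V}$ is free over $f_\emptyset(A_0)$.

We regard $f$ as a single tuple, listing all the $f_s(x)$ and all the $f(i)$. The pattern $\mathbf A$ is *rigid* if any two of its placements of the same shape are $\equiv$-equivalent.

Truncations of rigid patterns are rigid. Every $0$-pattern is rigid, by 1.10(1).

For a non-empty finite set $s$ of ordinals, consider the shapes
$$\bar s=(s,\mathcal P(s)),\qquad\partial s=(s,\mathcal P(s)\setminus\{s\}).$$
If $|s|\le n$, the maps $A_{ts}$ and the vertices give *canonical* placements of these shapes in $A_s$. If $|s|=n+1$, a placement of shape $\partial s$ in a small model $N$ amounts to a continuation of $\mathbf A$ to an $(n+1)$-pattern with last model $N$.

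**Claim 2.4.**

1. *Composing a placement with a morphism of patterns, or with an embedding of its ambient model, gives a placement.*
2. *The union of an increasing chain of placements of one shape is a placement of the union of the patterns, provided that union is small.*
3. *Let $e$ witness that $\mathbf A\preceq\mathbf B$ is nice, and let $f$ be a placement of $\mathbf A$ in $N$. The maps $\mathrm{Op}(f_s)e_{|s|}$ and the elements $f(i)$ form a placement $f*e$ of $\mathbf B$ in $\mathrm{Op}(N)$ extending $f$. For every embedding $j:N\to N'$,*
$$\mathrm{Op}(j)(f*e)=(jf)*e.$$
4. *Let $\mathbf A$ be an $n$-pattern, let $1\le|s|=k\le n$, and suppose $\mathbf A\restriction(k-1)$ is rigid. Every placement of shape $\partial s$ in a $\|A_k\|^+$-saturated model extends, in that model, to shape $\bar s$.*

*Proof.* In (1), (2) and (3), freeness follows from parts (2), (4) and (5) of 1.10 respectively. The other requirements follow from functoriality. In (4), the given placement is equivalent to the canonical one in $A_s$, so (E) supplies $f_s$. $\square_{2.4}$

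**Claim 2.5.** *Let $\mathbf A$ be a rigid $n$-pattern and $1\le k\le n$. There is no realization $c\in A_k$ of $p$ such that the vertices of $A_k$, together with $c$, are free over the base.*

*Proof.* Suppose there is such a $c$. Extend the canonical placement of shape $\bar k$ by $f(\infty)=c$. By 1.10(3) we get another placement by taking instead a realization of $p^{A_k}$ as $f(\infty)$.

In the first placement $f(\infty)$ belongs to $A_k$. In the second it does not, by 1.8(3). So the two are inequivalent, contrary to rigidity. $\square_{2.5}$

From 2.6 to 2.12, $\nu$ is a cardinal with $\mu\le\nu$ and $\nu^+<\lambda$.

**Definition 2.6.** A *filtration* of a pattern $\mathbf A$ of size $\nu^+$ is an increasing continuous chain $\langle\mathbf A^\alpha:\alpha<\nu^+\rangle$ of patterns of size $\nu$ with union $\mathbf A$. It is *good* if $\mathbf A^\alpha\preceq\mathbf A^\beta$ is nice whenever $\alpha<\beta$. For a placement $f$ of $\mathbf A$, we write $f^\alpha$ for its restriction to $\mathbf A^\alpha$.

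Filtrations of models are defined in the same way. Filtrations exist by the Löwenheim–Skolem axiom, and any two agree on a club. Restricting to a club and reindexing preserves goodness.

**Lemma 2.7.** *Let $\mathbf A$ be a rigid $n$-pattern of size $\nu^+$ with a filtration $\langle\mathbf A^\alpha\rangle$. For each $\alpha$, let $e^\alpha$ witness that $\mathbf A^\alpha\preceq\mathbf A^{\alpha+1}$ is nice. Let $f$ be a placement of $\mathbf A$ in $N\in K_{\nu^+}$, and let $\langle N^\alpha\rangle$ be a filtration of $N$.*

*Then for a club of $\alpha<\nu^+$, the placement $f^\alpha$ lies in $N^\alpha$ and*
$$(N^\alpha,f^{\alpha+1};N)\equiv(N^\alpha,f^\alpha*e^\alpha;\mathrm{Op}(N^\alpha)).$$

*Proof.* Define placements $g^\alpha$ of $\mathbf A^\alpha$ in models $W^\alpha$ by
$$W^0=N,\qquad g^0=f^0,\qquad W^{\alpha+1}=\mathrm{Op}(W^\alpha),\qquad g^{\alpha+1}=g^\alpha*e^\alpha,$$
taking unions at limits. By 2.4, $g=\bigcup_\alpha g^\alpha$ is a placement of $\mathbf A$ in the large model $W=\bigcup_\alpha W^\alpha$. Rigidity gives $f\equiv g$. By (E) there is an embedding $j:N\to W$ with $jf=g$.

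Each $\mathbf A^\alpha$ and each $N^\alpha$ has size $\nu$, and $\nu^+$ is regular. So for a club of $\alpha$, the placement $f^\alpha$ lies in $N^\alpha$ and $j(N^\alpha)\subseteq W^\alpha$.

Fix such an $\alpha$, and let $j^\alpha:N^\alpha\to W^\alpha$ be the restriction of $j$. The embedding $\mathrm{Op}(j^\alpha):\mathrm{Op}(N^\alpha)\to W^{\alpha+1}$ agrees with $j$ on $N^\alpha$. By 2.4(3),
$$\mathrm{Op}(j^\alpha)(f^\alpha*e^\alpha)=g^\alpha*e^\alpha=g^{\alpha+1}=jf^{\alpha+1}.$$
Thus $j$ and $\mathrm{Op}(j^\alpha)$ send the two tuples in the statement to the same tuple of $W$. $\square_{2.7}$

**Claim 2.8.** *A rigid $n$-pattern $\mathbf A$ of size $\nu^+$ has a good filtration. Every member of a good filtration of $\mathbf A$ is rigid.*

*Proof.* We prove the first assertion by induction on $n$. For $n=0$ every filtration is good, because $\mathrm{Op}(A_0^\alpha)$ is large.

Let $n>0$ and $\mathbf B=\mathbf A\restriction(n-1)$. By induction, choose a filtration of $\mathbf A$ whose truncation is a good filtration of $\mathbf B$. Let $S$ be the set of $\alpha$ such that $\mathbf A^\alpha\preceq\mathbf A^\beta$ fails to be nice for some $\beta>\alpha$. It suffices to show that $S$ is non-stationary.

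Suppose it is stationary. Failure of niceness persists when $\beta$ increases. So, after restricting to a club and reindexing, we may assume that $\mathbf A^\alpha\preceq\mathbf A^{\alpha+1}$ is not nice for any $\alpha\in S$.

Choose witnesses $e^\alpha:\mathbf B^{\alpha+1}\to\mathrm{Op}(\mathbf B^\alpha)$ for all $\alpha$. Apply 2.7 to the canonical placement $f$ of $\mathbf B$, of shape $\partial n$, in $A_n$, with the filtration $\langle A_n^\alpha\rangle$. Take $\alpha\in S$ in the resulting club. By (E) there is an embedding
$$j:A_n^{\alpha+1}\to\mathrm{Op}(A_n^\alpha)$$
over $A_n^\alpha$ with $jf^{\alpha+1}=f^\alpha*e^\alpha$. This equation says that $e^\alpha$ and $j$ together form a morphism $\mathbf A^{\alpha+1}\to\mathrm{Op}(\mathbf A^\alpha)$ over $\mathbf A^\alpha$, a contradiction.

For the second assertion, use 2.4(3) at successors and 2.4(2) at limits to extend any placement of $\mathbf A^\alpha$ to a placement of $\mathbf A$. Two placements of $\mathbf A^\alpha$ of the same shape then have equivalent extensions, so they are equivalent. $\square_{2.8}$

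**Definition 2.9.** Let $\mathbf A$ be a rigid $n$-pattern of size $\nu^+$, and let $|s|=n+1$. A placement $f$ of $\mathbf A$, of shape $\partial s$, in a saturated $N\in K_{\nu^+}$ is *primary* if there are a good filtration $\langle\mathbf A^\alpha\rangle$ and a filtration $\langle N^\alpha\rangle$ such that each $f^\alpha$ lies in $N^\alpha$ and the following holds.

> $(\dagger)$ If $\alpha<\beta<\nu^+$ and $g$ is a placement of $\mathbf A^\beta$, of shape $\partial s$, which extends $f^\alpha$ and lies in some $N'\succeq N^\alpha$, then $(N^\alpha,g;N')\equiv(N^\alpha,f^\beta;N)$.

**Lemma 2.10.** *Every rigid $n$-pattern $\mathbf A$ of size $\nu^+$ has a primary placement.*

*Proof.* Fix a good filtration $\langle\mathbf C^\gamma:\gamma<\nu^+\rangle$ of $\mathbf A$. We construct increasing continuous sequences of ordinals $\gamma(\alpha)<\nu^+$, models $N^\alpha\in K_\nu$, and placements $f^\alpha$ of $\mathbf A^\alpha:=\mathbf C^{\gamma(\alpha)}$ in $N^\alpha$, all of shape $\partial s$.

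Put $\gamma(0)=0$. In a large extension of $A^0_0$, choose realizations of $q$, indexed by $s$, which are free over $A_0^0$. Let $f^0_\emptyset$ be the inclusion. Define $f_t^0$ for non-empty $t\subsetneq s$ by induction on $|t|$, using 2.8 and 2.4(4). Let $N^0$ be a submodel of cardinality $\nu$ containing this placement. At limits take unions.

Call stage $\alpha$ *ambiguous* if, for some $\gamma>\gamma(\alpha)$, there are two placements $g,g'$ of $\mathbf C^\gamma$, extending $f^\alpha$ and lying in extensions of $N^\alpha$, such that
$$(N^\alpha,g)\not\equiv(N^\alpha,g').$$
If $\alpha$ is ambiguous, let $\gamma(\alpha+1)$ be such a $\gamma$. Otherwise let $\gamma(\alpha+1)=\gamma(\alpha)+1$. Next choose a witness $e^\alpha$ that $\mathbf A^\alpha\preceq\mathbf A^{\alpha+1}$ is nice.

If $\alpha$ is not ambiguous, put $f^{\alpha+1}=f^\alpha*e^\alpha$. If it is ambiguous, choose $f^{\alpha+1}\in\{g,g'\}$ so that
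$$(N^\alpha,f^{\alpha+1})\not\equiv(N^\alpha,f^\alpha*e^\alpha).$$
In both cases, pass to a large extension of the ambient model of $f^{\alpha+1}$. Inside it choose $N^{\alpha+1}\in K_\nu$ which contains $N^\alpha$ and $f^{\alpha+1}$ and realizes all of $S(N^\alpha)$. This is possible by 1.4(1),(2).

The union $N=\bigcup_\alpha N^\alpha$ is saturated of cardinality $\nu^+$, and $f=\bigcup_\alpha f^\alpha$ is a placement of $\mathbf A$ in it. By 2.7, there is a club containing no ambiguous stage. Restricting both filtrations to this club gives $(\dagger)$. $\square_{2.10}$

**Claim 2.11.** *Let $f$ be a primary placement of $\mathbf A$ in $N$. If $g$ is a placement of $\mathbf A$ of the same shape in a $\nu^+$-saturated model $M$, then $g=jf$ for some embedding $j:N\to M$.*

*Proof.* We build an increasing continuous chain of embeddings $j^\alpha:N^\alpha\to M$ with $j^\alpha f^\alpha=g^\alpha$. Rigidity and (E) give $j^0$.

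Given $j^\alpha$, identify $N^\alpha$ with its image and apply $(\dagger)$. This yields $(N^\alpha,f^{\alpha+1})\equiv(j^\alpha,g^{\alpha+1})$, and (E) gives $j^{\alpha+1}$. Finally let $j=\bigcup_\alpha j^\alpha$. $\square_{2.11}$

**Lemma 2.12.** *Let $\mathbf A$ be a rigid saturated $n$-pattern of size $\nu^+$. Let $f$ be a primary placement of $\mathbf A$ in $N$, with filtrations as in 2.9. For each $\alpha<\nu^+$, the $(n+1)$-pattern $\mathbf B^\alpha$ obtained by continuing $\mathbf A^\alpha$ with $(N^\alpha,f^\alpha)$ is rigid.*

*Proof.* We show that all placements of $\mathbf B^\alpha$ of shape $(V,Q)$ are equivalent, by induction on the number of $(n+1)$-element members of $Q$. If there are none, use the rigidity of $\mathbf A^\alpha$, given by 2.8.

Otherwise fix such a member $s$, and put $Q'=Q\setminus\{s\}$. After relabelling, $f$ has shape $\partial s$. For $t\in Q'$ we have $t\cap s\subsetneq s$, so we may define
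$$R_t=f_{t\cap s}(A_{t\cap s})\preceq N.$$
These models are $\nu^+$-saturated and increase with $t$.

*Step 1. There is a placement $r$ of $\mathbf B^\alpha$ in $N$, of shape $(V,Q')$, which agrees with $f^\alpha$ on $\partial s$ and all of whose entries are entries of $f$.*

On $\partial s$ let $r$ be $f^\alpha$. For $i\in V\setminus s$, choose elements $r(i)\in R_\emptyset$ of the required types, forming a tuple which is free over $f_\emptyset(A_0^\alpha)$. The tuple $(f(i))_{i\in s}$ is free over $R_\emptyset$. By 1.10(2),(3), the whole tuple $(r(i))_{i\in V}$ is therefore free over $f_\emptyset(A_0^\alpha)$.

For $t\in Q'$ with $t\not\subseteq s$, we define $r_t$ with range in $R_t$, by induction on $|t|$. The part of $r$ already defined on $\partial t$ lies in $R_t$. Since $\mathbf A^\alpha$ is rigid, 2.4(4) supplies $r_t$. This completes Step 1.

As $r$ has $\nu$ entries, there is $\beta>\alpha$ such that all of them are entries of $f^\beta$.

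*Step 2. Every placement $g$ of $\mathbf B^\alpha$ of shape $(V,Q)$ is equivalent to $(N^\alpha,r)$.*

We may assume that the ambient model $M$ of $g$ is large and that $g_s$ is the inclusion of $N^\alpha$ in $M$. Then $g$ agrees with $f^\alpha$ on $\partial s$.

Let $g'$ be the restriction of $g$ to $(V,Q')$. By the induction hypothesis $r\equiv g'$, so (E) gives an embedding $j:N\to M$ with $jr=g'$. In particular $jf^\alpha=f^\alpha$.

Hence $jf^\beta$ is a placement of $\mathbf A^\beta$ in $M\succeq N^\alpha$ which extends $f^\alpha$. By $(\dagger)$,
$$(N^\alpha,jf^\beta;M)\equiv(N^\alpha,f^\beta;N).$$
Selecting the entries that make up $r$ gives $(N^\alpha,jr;M)\equiv(N^\alpha,r;N)$. The tuple on the left is $g$. The tuple on the right does not depend on $g$. $\square_{2.12}$

**Conclusion 2.13.** *For all $n<\omega$ and $1\le m<\omega$ there is a rigid saturated $n$-pattern of size $\mu^{+m}$.*

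*Proof.* We use induction on $n$, for all $m$ at once. For $n=0$, take a saturated extension of $M_*$ of cardinality $\mu^{+m}$. It exists by 1.4(1)–(3).

For the induction step, put $\nu=\mu^{+m}$. Then $\nu^+<\lambda$. Take a rigid saturated $n$-pattern of size $\nu^+$, and continue it by a primary placement to an $(n+1)$-pattern $\mathbf B$. Then $\mathbf B$ is saturated, and by 2.12 it has a filtration by rigid patterns $\mathbf B^\alpha$.

By 1.4(2), a club of $\alpha$ has the following property: for all $\beta<\alpha$ and $k\le n+1$, every type in $S(B_k^\beta)$ is realized in $B_k^\alpha$. Since $\nu$ is regular, this club contains an $\alpha$ of cofinality $\nu$. For that $\alpha$ the pattern $\mathbf B^\alpha$ is saturated, by 1.4(3). $\square_{2.13}$

## 3. Categoricity above and below $\lambda$

This section contains the main theorems. We first show that proper extensions of sufficiently saturated models always add a realization of a minimal type. We then classify the $\mu^+$-saturated models.

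Call $p\in S(M_*)$, with $M_*\in K_\mu$, *minimal* if it is non-algebraic and, for every small $M\succeq M_*$, its only non-algebraic extension to $M$ is $p^M$. A non-forking extension of a minimal type to a model in $K_\mu$ is again minimal.

**Claim 3.1.** *There is a minimal type.*

*Proof.* Suppose not. We construct increasing sequences of models $M_n\in K_\mu$ and non-algebraic types $p_n\in S(M_n)$ such that $p_{n+1}$ forks over $M_n$.

Start with any non-algebraic $p_0$. Since $p_n$ is not minimal, it has a non-algebraic forking extension $r$ over a small model. Choose a submodel $M_{n+1}\succeq M_n$ of cardinality $\mu$ over which $r$ does not fork. By 1.8(1), $p_{n+1}=r\restriction M_{n+1}$ forks over $M_n$.

Using (E), choose models $N_n\succeq M_n$ in $K_\mu$, realizations $b_n\in N_n$ of $p_n$, and embeddings $N_n\to N_{n+1}$ over $M_n$ sending $b_n$ to $b_{n+1}$. Their direct limit gives a type over $\bigcup_nM_n$ extending every $p_n$. This type forks over every $M_n$, contrary to 1.8(4). $\square_{3.1}$

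**Theorem 3.2.** *Let $M_*\in K_\mu$, let $p\in S(M_*)$ be minimal, and let $q\in S(M_*)$ be non-algebraic. There are $M\succeq M_*$ in $K_\mu$ and realizations $b$ of $q^M$ and $c$ of $p^M$, in a common extension of $M$, such that*
$$\mathrm{tp}(bc/M)\ne q^M\otimes p^M.$$

*Proof.* Suppose not. Then there are no such $b,c$ over any small $M\succeq M_*$ either. Indeed, $\mathrm{tp}(bc/M)$ does not fork over some $M'\in K_\mu$ with $M_*\preceq M'\preceq M$. Its restriction to $M'$ is $q^{M'}\otimes p^{M'}$, so by 1.9 it equals $q^M\otimes p^M$.

We apply Section 2 with the data $M_*,p,q$.

*Step 1. In a rigid pattern $\mathbf A$, every realization of $p$ in $A_k$ lies in the base.*

Let $k$ be least such that some $c\in A_k$ is a counterexample. Then $k\ge1$. Put $s=\{0,\dots,k-1\}$, $t=s\setminus\{k-1\}$ and $M=A_{ts}(A_t)$, and let $b$ be the last vertex of $A_k$.

By the choice of $k$, we have $c\notin M$. Since $p$ is minimal, $c$ realizes $p^M$.

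Restrict the canonical placement to the shape $(s,\mathcal P(t))$. Replacing $b$ by a realization of $q^M$ gives another placement of this shape, by 1.10(3). Rigidity therefore shows that $b$ realizes $q^M$.

By our supposition, $bc$ is free over $M$. By 1.10(3), the vertices of $A_k$ together with $c$ are free over the base. This contradicts 2.5.

*Step 2. There is an $\omega$-diagram $\mathbf D$ such that the two vertices of $D_2$ are distinct, and every realization of $p$ in any $D_k$ lies in the base.*

By 2.13, choose for each $n$ a rigid saturated $n$-pattern $\mathbf A^{(n)}$ of size $\mu^{+(n+1)}$. We construct a morphism $e:\mathbf A^{(n)}\to\mathbf A^{(n+1)}\restriction n$.

Saturation gives $e_0$ over $M_*$. Suppose $1\le k\le n$ and $e_l$ is defined for all $l<k$. Compose these maps with the canonical placement of shape $\partial k$ in $A_k^{(n+1)}$. The result is a placement of $\mathbf A^{(n)}$ in a $\mu^{+(n+2)}$-saturated model. Its extension to shape $\bar k$, given by 2.4(4), supplies $e_k$.

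Let $D_k$ be the direct limit of the models $A_k^{(n)}$, $n\ge k$, along these morphisms. The $D_k$ form an $\omega$-diagram. Its two required properties follow from 1.10(6) and Step 1.

*Step 3. The contradiction.*

Choose $\mathbf D'\preceq\mathbf D$, with all models of cardinality $\mu$, which is closed under the partial inverses of the maps $D_\sigma$. There are only countably many of these maps, so $\omega$ applications of the Löwenheim–Skolem axiom suffice. Then $\mathbf D'$ retains both properties of Step 2.

The model $\mathbf D'(\lambda)$ has cardinality $\lambda$, since its $\lambda$ vertices are distinct. All its realizations of $p$ lie in the image $M$ of $D'_0$. So it omits the non-algebraic type $p^M$, where $\|M\|=\mu$. This contradicts 1.4(1). $\square_{3.2}$

From now on fix $M_*\in K_\mu$ and a minimal $p\in S(M_*)$.

**Conclusion 3.3.** *Let $N$ be $\mu^+$-saturated, and let $M\preceq N$ be a proper submodel. Suppose $M$ is the union of a directed family of $\mu^+$-saturated submodels $M_t\succeq M_*$. Then $p$ is realized in $N\setminus M$.*

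*Proof.* Fix $b\in N\setminus M$. Let $\mathcal X$ be the family of all $R\in K_\mu$ such that $M_*\preceq R\preceq M_t$ for some $t$. This family is directed and has union $M$.

There is $R_0\in\mathcal X$ such that $\mathrm{tp}(b/R)$ does not fork over $R_0$ whenever $R_0\preceq R\in\mathcal X$. Otherwise we could build an $\omega$-chain in $\mathcal X$ along which the type of $b$ forks at every step, contrary to 1.8(4). Let $q=\mathrm{tp}(b/R_0)$, a non-algebraic type.

Apply 3.2 to $R_0$, $p^{R_0}$ and $q$. We obtain $R_1\succeq R_0$ in $K_\mu$ and realizations $b',c'$ of $q^{R_1},p^{R_1}$ whose joint type is not the product. Since the $M_t$ are $\mu^+$-saturated, we may take $R_1\in\mathcal X$.

Now $b$ realizes $q^{R_1}$. By (E) there is $c\in N$ with
$$\mathrm{tp}(bc/R_1)=\mathrm{tp}(b'c'/R_1).$$
Suppose $c\in M$. Choose $R\in\mathcal X$ containing $R_1$ and $c$. Then $b$ realizes $q^R$, so by 1.9 the pair $bc$ realizes $q^{R_1}\otimes p^{R_1}$, a contradiction. Thus $c$ is a realization of $p$ in $N\setminus M$. $\square_{3.3}$

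For the rest of the proof we use Section 2 with $q=p$.

**Claim 3.4.** *Let $\mathbf A$ be a rigid saturated $n$-pattern of size $\mu^+$.*

1. *If $1\le k\le n$ and a $\mu^+$-saturated $M\preceq A_k$ contains the base and the vertices, then $M=A_k$.*
2. *If $1\le|s|\le n$, every placement of $\mathbf A$ of shape $\partial s$ in a $\mu^+$-saturated model extends, in that model, to shape $\bar s$.*
3. *$\mathbf A$ can be continued to a rigid saturated $(n+1)$-pattern of size $\mu^+$.*

*Proof.* (1) Otherwise 3.3 gives a realization $c\in A_k\setminus M$ of $p$. By minimality it realizes $p^M$. By 1.10(3), the vertices together with $c$ are free over the base, contrary to 2.5.

(2) Let $k=|s|$. By 2.10 with $\nu=\mu$, the pattern $\mathbf A\restriction(k-1)$ has a primary placement $f$ in some model $N$. By 2.11, an embedding $j:N\to A_k$ carries $f$ to the canonical placement. By (1), $j$ is onto. So the canonical placement in $A_k$ is itself primary, and 2.11 applies to it.

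(3) By 2.13, take a rigid saturated $(n+1)$-pattern $\mathbf B$ of size $\mu^+$. It suffices to find an isomorphism $e:\mathbf A\to\mathbf B\restriction n$.

Let $e_0:A_0\to B_0$ be an isomorphism over $M_*$. Given $e_l$ for $l<k$, compose these maps with the canonical placement of shape $\partial k$ in $B_k$. Part (2) then supplies $e_k:A_k\to B_k$. Its image is $\mu^+$-saturated and contains the base and the vertices of $B_k$. By (1), applied to $\mathbf B$, it is onto. $\square_{3.4}$

By 3.4(3), there is an $\omega$-pattern $\mathbf P$ of size $\mu^+$ all of whose finite truncations are rigid and saturated.

**Theorem 3.5.** *Every $\mu^+$-saturated model is isomorphic to $\mathbf P(\theta)$ for some cardinal $\theta$, possibly finite. Hence any two $\mu^+$-saturated models of the same cardinality are isomorphic.*

*Proof.* Let $N$ be $\mu^+$-saturated, of any cardinality. By joint embedding and saturation, we can embed $P_0$ into $N$ along a filtration. So assume $P_0\preceq N$.

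By Zorn's lemma, choose a maximal set of realizations of $p$ in $N$ all of whose finite subsets are free over $P_0$. Enumerate it without repetition as $\{a_i:i<\theta\}$, where $\theta$ is a cardinal.

We define compatible embeddings $f_s:P_s\to N$, for finite $s\subseteq\theta$, by induction on $|s|$. Let $f_\emptyset$ be the inclusion. For non-empty $s$, the maps $f_t$ with $t\subsetneq s$ and the elements $a_i$ with $i\in s$ form a placement of shape $\partial s$. Use 3.4(2) to obtain $f_s$.

These maps induce an isomorphism from $\mathbf P(\theta)$ onto
$$M=\bigcup_sf_s(P_s)\preceq N,$$
and $M$ contains every $a_i$.

Suppose $M\ne N$. By 3.3, some $c\in N\setminus M$ realizes $p$. For each finite $s\subseteq\theta$, minimality shows that $c$ realizes $p^{f_s(P_s)}$. By 1.10(3), the set $\{a_i:i\in s\}\cup\{c\}$ is free over $P_0$. This contradicts maximality. Hence $N\cong\mathbf P(\theta)$.

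Finally, $\|N\|=\theta+\mu^+$. So if $\|N\|>\mu^+$, then $\theta=\|N\|$. In cardinality $\mu^+$, use the uniqueness of saturated models. $\square_{3.5}$

**Theorem 3.6.** *Let $\mathcal K$ be an AEC, let $\mu\ge LS(\mathcal K)$, and let $\lambda\ge\mu^{+\omega}$. Suppose that $\mathcal K_{\ge\mu}$ has an extension functor, that $\mathcal K_{[\mu,\lambda)}$ has amalgamation, and that $\mathcal K$ is categorical in $\lambda$. Then there is $\chi<h(\mu)$ such that $\mathcal K$ is categorical in every cardinal $\ge\min\{\lambda,\chi\}$.*

*Proof.* Models exist in all cardinals $\ge\mu$, and those of cardinality $\ge\lambda$ are $\mu^+$-saturated. By 3.5, it suffices to find $\chi$ with $\mu<\chi<h(\mu)$ such that every model of cardinality $\ge\chi$ is $\mu^+$-saturated.

Given $M\in K_\mu$ and $r\in S(M)$, consider the extensions of $M$ which omit $r$, with the elements of $M$ named by constants. Closed under isomorphism and ordered by $\preceq$, they form an AEC with Löwenheim–Skolem number $\le\mu$. By 1.4(1), it has no large member. By 1.4(4), the cardinalities of its members are bounded by some $\chi_{M,r}<h(\mu)$.

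There are at most $2^\mu$ pairs $(M,r)$ up to isomorphism, whereas $h(\mu)$ has cofinality $(2^\mu)^+$. Choose $\chi<h(\mu)$ above $\mu$ and above all the $\chi_{M,r}$. By 1.4(3), it is as required. $\square_{3.6}$

*Proof of Theorem 0.1.* In both cases $\mathcal K_{\ge\mu}$ is an AEC with Löwenheim–Skolem number $\mu$. The Kolman–Shelah theorem says that categoricity in $\lambda>\mu$ implies amalgamation in $\mathcal K_{[\mu,\lambda)}$. See [KS96, 5.5] for theories and [KS24] for AECs.

Let $U$ be a $\kappa$-complete non-principal ultrafilter on $\kappa$. Put $F(M)=M^\kappa/U$, and let $d_M$ be the diagonal map. By Łoś's theorem, $F(M)\in K$, the map $d_M$ is an embedding, and ultrapowers of embeddings are embeddings. This is classical for $L_{\kappa,\omega}$, and is proved in [Bo14, §4] for AECs with $LS(\mathcal K)<\kappa$.

Since $\|M\|\ge\kappa$, there is an injection $\kappa\to M$, and its class lies outside $d_M(M)$. This gives 1.2(a). If $M\preceq N$ and a function $\kappa\to M$ equals $b\in N$ almost everywhere, then $b\in M$. This gives 1.2(b).

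Thus 3.6 applies and yields the categoricity statement. In particular, $\mathcal K$ is categorical in arbitrarily large cardinals. Applying the Kolman–Shelah theorem at those cardinals gives amalgamation in all of $\mathcal K_{\ge\mu}$. $\square_{0.1}$

**Discussion 3.7.**

1) *Starting below $\mu^{+\omega}$.* Each step in 2.13 uses up one successor cardinal, and this is the only reason for assuming $\lambda\ge\mu^{+\omega}$. We do not know whether, for measurable $\kappa$, categoricity in a single $\mu^{+m}$ with $1\le m<\omega$ transfers upward.

2) *Below $h(\mu)$.* Theorem 3.5 gives uniqueness of $\mu^+$-saturated models in every cardinal above $\mu$. Any remaining failure of categoricity above $\mu$ must therefore come from a model omitting a type over a submodel of cardinality $\mu$. We do not claim that the bound on $\chi$ is best possible.

3) *Without a measurable cardinal.* Theorem 3.6 needs no large cardinal. We leave open whether its extension functor can be replaced, in ZFC, by the assumption that there are no maximal models.
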